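\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ms}{\mathscr}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\ol}{\overline}
\newcommand{\cs}{\mathrm{cs}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Nagata compactification for algebraic stacks with proper stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which separated algebraic stacks of finite type have a Nagata compactification, without assuming that the stabilizers are finite. The condition is that the abelian varieties contained in the stabilizers have potentially good reduction. This follows from an embedding theorem for all separated stacks of finite type, valid in any characteristic over any quasi-compact base with affine stabilizers.
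\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $f:X\to S$ be separated and of finite type, with $S$ quasi-compact and quasi-separated. A \emph{compactification} of $X$ is an open immersion $X\to\ol X$ over $S$ with $\ol X$ proper over $S$. Conrad, Lieblich and Olsson \cite[Thm.~1.2.1]{clo} proved that one exists whenever $X$ and $S$ are algebraic spaces.

For algebraic stacks the same statement is false. Separatedness now means that the diagonal is proper, so the relative stabilizers are proper group schemes and may contain abelian varieties. This happens for the moduli of curves of genus one, for gerbes under abelian schemes, and for quotients by actions of abelian varieties. If $E$ is a Tate curve over $\mathbf Q_p$, then $BE$ is separated and of finite type over $\Z_p$. It has no compactification, because a proper group scheme cannot contain a degenerating abelian variety.

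We show that this is the only obstruction. When the obstruction is present, one can still add to $X$ all the limit points that it does not forbid, and remain separated and of finite type.

\subsection{Main results}

The closest earlier results are the compactification theorems for:
\begin{enumerate}
\item schemes, by Nagata \cite{nagata} (see \cite{conrad} for Deligne's treatment of the general case);
\item algebraic spaces, by Raoult \cite{raoult} in special cases and by \cite{clo} in general, with another proof by Temkin and Tyomkin \cite{tt};
\item Deligne--Mumford stacks in characteristic zero, and under a tameness condition in general, by Rydh \cite{rydh-tame}.
\end{enumerate}
In each of these the diagonal of $f$ is finite. The purpose of this paper is to remove that hypothesis.

Let $f:X\to S$ be a separated map of finite type between algebraic stacks. For a field $F$ and $x\in X(F)$, let $G_x$ be the automorphism group scheme of $x$, and let $K_x=\ker(G_x\to G_{f(x)})$. The proper group $K_x$ contains a unique abelian subvariety $A_x$ of the same dimension, namely the kernel of $K_x\to\Spec\Gamma(K_x,\OO)$ \cite[III,~\S3,~8.2]{dg}. The formation of $A_x$ commutes with extension of $F$.

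\begin{definition}
A \emph{test} for $f$ consists of a valuation ring $R$ with fraction field $F$, a map $\Spec R\to S$, and an $S$-map $x:\Spec F\to X$. The test \emph{has a center} if $x$ extends to an $S$-map $\Spec R'\to X$ for some extension of valuation rings $R\subseteq R'$. It is \emph{good} if $A_x$ has potentially good reduction, that is, extends to an abelian scheme over some such $R'$.

We call $X$ \emph{complete} over $S$ if every good test has a center. A \emph{completion} of $X$ is an open immersion over $S$ into a stack that is separated, of finite type and complete over $S$.
\end{definition}

For comparison, $f$ is proper if and only if every test has a center.

\begin{theorem}\label{main}
Let $S$ be a quasi-compact algebraic stack with affine stabilizers, for instance a quasi-compact and quasi-separated algebraic space. Every separated map of finite type $f:X\to S$ from an algebraic stack admits a completion $X\to\ol X$. If $f$ is finitely presented, then $\ol X$ can be chosen finitely presented over $S$.
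\end{theorem}

The next theorem shows that no more can be asked of $\ol X$, and it decides when a compactification exists.

\begin{theorem}\label{criterion}
Let $f:X\to S$ be as in Theorem $\ref{main}$.
\begin{enumerate}
\item Every test that has a center is good.
\item The stack $X$ has a compactification if and only if every test for $f$ is good. In that case every completion in which $X$ is dense is proper over $S$.
\item The stack $X$ is complete if and only if it is closed in every separated stack of finite type over $S$ that contains it as an open substack.
\end{enumerate}
\end{theorem}

\begin{example}
For an elliptic curve $E$ over $\mathbf Q_p$, the stack $BE$ has a compactification over $\Z_p$ exactly when $j(E)\in\Z_p$. The stack of smooth curves of genus one is complete but not proper over $\Z$. If $\ms A$ is an abelian scheme over $S$, then every $\ms A$-gerbe over a separated algebraic space of finite type over $S$ has a compactification, whether or not its class is torsion.
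\end{example}

\begin{remark}
When $f$ has finite diagonal every test is good, so Theorem \ref{criterion} gives a compactification. The argument below covers this case along the way, but its subject is the case $A_x\neq0$. We do not treat bases with non-affine stabilizers or non-separated diagonal. We also do not assert that the compactification of a Deligne--Mumford stack is Deligne--Mumford outside characteristic zero.
\end{remark}

Here is the plan. In \S\ref{finitecase} the base is of finite type over $\Z$, and we argue by noetherian induction. Let $U\subseteq X$ be a small open substack. In \S\ref{pinch} we attach a completion of $X-U$ to $X$, and in \S\ref{remove} we show that a complete closed substack may be deleted. What remains is a stack $V\supseteq U$ over which we have little control, and which we may blow up only outside $U$. So $U$ must be chosen in advance to suit \emph{every} such $V$. This is the main step, carried out in \S\ref{inertia}: after a blow-up, $V$ carries a torsor under an abelian scheme whose total space has finite relative stabilizers. In \S\ref{branch} this torsor is used to map $V$ to a relative version of Alexeev and Knutson's stack of branchvarieties \cite{ak}. General bases are reached by approximation in \S\ref{approx}. The appendix contains the facts on blow-ups that we use.

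The division into a geometric part and an approximation part follows \cite{clo}. The use of Ferrand pushouts in compactification problems goes back to Temkin and Tyomkin \cite{tt}. The appendix owes much to Rydh's methods, as indicated there.

\subsection{Terminology and conventions}\label{conv}

As in \cite{lmb}, algebraic stacks have quasi-compact and separated diagonal. ``Representable'' means representable in algebraic spaces, and subscripts denote base change. In the rest of this subsection, in \S\ref{finitecase} and in the appendix, stacks are of finite type over $\Z$, apart from evident exceptions such as spectra of local rings.

A map to $Y$ is \emph{quasi-projective} (resp.\ \emph{projective}) if it factors through an immersion (resp.\ a closed immersion) into $\PP(\ms F)$ for a coherent sheaf $\ms F$ on $Y$. Quasi-projectivity is equivalent to the existence of a relatively ample line bundle \cite[Thm.~8.6]{rydh-sheaves}. Hence it is stable under composition and holds for quasi-affine maps. By Zariski's Main Theorem \cite[16.5]{lmb}, a representable, separated, quasi-finite map is a schematically dense open immersion followed by a finite map.

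If $X'\to X$ is projective (for example finite) and $x'\mapsto x$, then
\begin{equation}\label{sameA}
A_{x'}=A_x,
\end{equation}
since an abelian variety acts trivially on the vector space $x^*\ms F$. So completeness passes from $X$ to $X'$. It is also stable under base change and depends only on $X_{\rm red}$.

For $U\subseteq Y$ open, a \emph{$U$-admissible blow-up} of $Y$ is a finite composite of blow-ups with centers disjoint from $U$. We use three elementary facts.
\begin{enumerate}
\item[(B1)] A $(U\cap V)$-admissible blow-up of an open $V\subseteq Y$ extends to a $U$-admissible blow-up of $Y$, by taking closures of the centers.
\item[(B2)] Given $X\to Y$ and a $U$-admissible blow-up $Y'\to Y$, blowing up the preimages of the centers gives an $X_U$-admissible blow-up of $X$ that is closed in $X\times_YY'$. This is the \emph{strict transform}.
\item[(B3)] After one more blow-up, $U$ is the complement of an effective Cartier divisor. Then $U\to Y'$ is affine and schematically dense, and the strict transform is the schematic closure of $X_U$.
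\end{enumerate}

If $P\to S$ has finite diagonal, it has a \emph{relative coarse space} $P\to P_{\cs}\to S$ (\cite{km}, \cite[Thm.~3.1]{aov}). The first map is a proper universal homeomorphism, is initial among maps to stacks representable over $S$, and is compatible with flat base change. The second map is representable and separated. Smooth-locally on $P_{\cs}$, the stack $P$ has a finite flat cover by an affine scheme \cite[\S6]{rydh-quot}.

We write $\ms M_{g,d}$ for the stack of $g$-dimensional abelian schemes with a polarization of degree $d^2$. It is a separated Deligne--Mumford stack of finite type over $\Z$, and adding a level $n\geq3$ structure gives a fine moduli space over $\Z[1/n]$ (\cite[Ch.~7]{git}, \cite[I,~\S4]{fc}). Let $\ms T_{g,d}$ be the stack of triples $(\ms B,\lambda,P)$ with $(\ms B,\lambda)\in\ms M_{g,d}$ and $P$ a $\ms B$-torsor. It is the classifying stack of the universal abelian scheme, so it is proper over $\ms M_{g,d}$. We allow $g=0$. Recall that potentially good reduction is invariant under isogeny, and that polarizations extend over an abelian scheme model over a valuation ring.

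\section{The case of finite type over $\Z$}\label{finitecase}

In this section $S$ is of finite type over $\Z$ and has affine stabilizers. An \emph{$S$-stack} means an algebraic stack that is separated and of finite type over $S$.

\subsection{Abelian varieties in the inertia}\label{inertia}

We trade the abelian varieties $A_x$ for the fibers of a torsor.

\begin{definition}
An \emph{isogeny torsor} on an $S$-stack $V$ is a torsor $P\to V$ under an abelian scheme $\ms B\to V$ such that $P\to S$ has finite diagonal and $\dim A_x\geq\dim\ms B_x$ for all geometric points $x$ of $V$.
\end{definition}

Since $P$ is separated over $S$, the first condition says that $A_p=0$ for all points $p$ of $P$. By \eqref{sameA}, isogeny torsors pull back along projective maps.

\begin{lemma}\label{homog}
Let $P\to V$ be an isogeny torsor under $\ms B$.
\begin{enumerate}
\item For each geometric point $x$, the group $A_x$ is isogenous to $\ms B_x$ and acts transitively on $P_x$. In particular $|P|\to|V|$ is a homeomorphism.
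\item Every $S$-map from $P$ to an $S$-stack $M$ that is representable over $S$ factors uniquely through $V$. In particular there is a map $V\to P_{\cs}$, and it does not depend on the choice of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $p\in P_x$ and use it to identify $P_x$ with $\ms B_x$. The stabilizer of $p$ in $K_x$ is the finite group $K_p$. Hence the orbit map $A_x\to\ms B_x$ has finite fibers. It preserves the origins, so it is a homomorphism, and it is an isogeny for reasons of dimension. The open map $|P|\to|V|$ is therefore bijective.

In (2), the map from $P_x$ to the corresponding fiber of $M\to S$ is $A_x$-invariant, hence constant. The schematic image of the proper map $P\to V\times_SM$ is thus finite over $V$. The direct image of $\OO_P$ is $\OO_V$, so the map from $P$ to this image factors through a section. Uniqueness holds since $P\to V$ is faithfully flat. The last assertion follows from the universal property of $P_{\cs}$.
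\end{proof}

For a torsor $P_1$ under an abelian scheme, we write $P_N$ for its pushout along multiplication by $N\geq1$. The map $P_1\to P_N$ is finite, flat and surjective. A stack has the \emph{resolution property} if every coherent sheaf is a quotient of a vector bundle.

\begin{proposition}\label{generic}
Let $X$ be a non-empty reduced $S$-stack. There exist an integral regular open $U\subseteq X$, a polarized abelian scheme $(\ms A,\lambda)$ over $U$, a closed embedding of groups $\ms A\to I_{U/S}$ into the relative inertia that identifies each $\ms A_x$ with $A_x$, and an $\ms A$-torsor $P_1\to U$, such that for every $N\geq1$:
\begin{enumerate}
\item $P_N$ is an isogeny torsor;
\item $P_N$ has affine diagonal and the resolution property;
\item $(P_N)_{\cs}$ is quasi-projective over $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1} (the generic point). After shrinking, $X$ is a gerbe over an integral affine scheme \cite[11.5]{lmb}. Let $\ms G\to\Spec k$ be its generic fiber. The description of $A_x$ as a kernel commutes with flat base change, so it defines an abelian subscheme $\ms A\subseteq I_{\ms G/S}$.

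Choose a finite extension $k'/k$ and $x\in\ms G(k')$. After enlarging $k'$, the group $G'=(G_x)^0_{\rm red}$ is smooth, and there is a homomorphism $\phi:G'\to A_x$ restricting to multiplication by some $m\geq1$ on $A_x$. Indeed, over $\ol k$ this follows from Chevalley's structure theorem and Poincar\'e reducibility. The map $\nu:BG'\to\ms G$ is finite flat, of degree $e\geq1$ say. By rigidity $A_x$ is central in $G'$, so $\nu^*\ms A$ is the constant abelian scheme $A_x$.

An ample line bundle on $A_x$ therefore gives a relatively ample line bundle on $\nu^*\ms A$. Its norm is relatively ample on $\ms A$ and defines $\lambda$. The homomorphism $\phi$ gives a $\nu^*\ms A$-torsor $P'$ on $BG'$, on which the subgroup $\nu^*\ms A$ of the inertia acts through $[m]$. The Weil restriction $\nu_*P'$ is a torsor under $\nu_*\nu^*\ms A$. Let $P_1$ be its pushout along the trace $\nu_*\nu^*\ms A\to\ms A$ \cite[XVII,~6.3.13--6.3.15]{sga4}. The trace restricts to $[e]$ on $\ms A$, so $\ms A\subseteq I_{\ms G/S}$ acts on $P_1$ through $[em]$. Hence $P_1$ has finite stabilizers relative to $S$.

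{\bf Step 2} (spreading out). These data extend over an integral regular open $U$. By semicontinuity of fiber dimension we may shrink $U$ so that $\ms A_x=A_x$ everywhere and $P_1\to S$ has finite diagonal. Then (1) holds for $N=1$, and for all $N$ by \eqref{sameA}.

By Lemma \ref{homog}(1), every open substack of $P_1$ is the preimage of one of $U$. The stabilizers of $P_1$ are affine, being finite over those of $S$. So we may shrink $U$ until $P_1$ is the quotient of a quasi-affine scheme by some $\mathrm{GL}_n$ \cite[Prop.~2.6]{hr}. For stacks with affine stabilizers, being such a quotient is equivalent to the resolution property and implies that the diagonal is affine \cite{totaro,gross}. The resolution property descends along $\rho:P_1\to P_N$. Namely, a surjection $\ms E\to\rho^!\ms F$ from a vector bundle gives surjections
\[
\rho_*\ms E\longrightarrow(\rho_*\OO)^\vee\otimes\ms F\longrightarrow\ms F .
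\]
This proves (2). By Lemma \ref{genqp} we may shrink $U$ so that (3) holds for $N=1$. It then holds for all $N$ by Lemma \ref{homog}(2).
\end{proof}

The uniformity in $N$ is needed because, in the next result, $N$ depends on $V$.

\begin{proposition}\label{extend}
Let $U$ be as in Proposition $\ref{generic}$, and let $V$ be any $S$-stack containing $U$ as an open substack. After a $U$-admissible blow-up, $V$ is integral and:
\begin{enumerate}
\item $(\ms A,\lambda)$ extends to a polarized abelian scheme $(\ms B,\lambda)$ over $V$;
\item some $P_N$ extends to an isogeny torsor $P\to V$ under $\ms B$;
\item $P$ carries a vector bundle $\ms E$ such that the stabilizer of each geometric point $p$ acts faithfully on $\PP(\ms E_p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (B3) we may assume that $V$ is integral, and further blow-ups preserve this.

{\bf Step 1} (the abelian scheme). We claim that $U\to\ms M_{g,d}$ extends over an admissible blow-up. By Proposition \ref{weil}, in proving this we may pass to smooth covers as well as to admissible blow-ups. So let $W$ be an affine scheme smooth over $V$ on which a prime $\ell\geq3$ is invertible. The pullback $K$ of $I_{V/S}$ is a proper group algebraic space over $W$, and it contains $\ms A$ over $W_U$. By Corollary \ref{flatten}, after blowing up $W$ the schematic closure $H$ of $\ms A$ in $K$ is flat.

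Then $\ms A\times\ms A$ is schematically dense in $H\times_WH$, so $H$ is a commutative subgroup of $K$. On a fiber of $H$, the map $[\ell^r]$ is bijective on the tangent space at the origin. It therefore induces a surjective, hence bijective, endomorphism of the completed local ring, so it is \'etale. By the fibral flatness criterion $[\ell^r]$ is \'etale on $H$. Since $H$ is proper, $H[\ell^r]$ is finite \'etale over $W$ for all $r$.

Pass to an \'etale cover on which $H[\ell]$ is constant. Then $W_U$ maps to the fine moduli space of level $\ell$. Let $\Spec R\to W$ be a map from a discrete valuation ring with generic point in $W_U$. The $\ell$-power torsion of the generic fiber of $H_R$ is unramified, so that fiber has good reduction by the N\'eron--Ogg--Shafarevich criterion \cite[7.4/5]{blr}. The polarization and the level structure extend too. Hence the closure of the graph of the moduli map is proper over $W$. The map now extends over an admissible blow-up by Corollary \ref{flatten}. This proves the claim.

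{\bf Step 2} (the torsor). Assume now that $(\ms A,\lambda)$ extends over $V$, and choose a smooth surjection $W\to V$ from an affine scheme. The scheme $W_U$ is regular, and over a regular noetherian scheme every torsor under an abelian scheme has finite order \cite[XIII,~2.4]{raynaud}. So some $P_N$ is trivial over $W_U$. The map $(\ms A,\lambda,P_N):U\to\ms T_{g,d}$ therefore extends over $W$. As $\ms T_{g,d}$ is separated, Proposition \ref{weil} shows that after a blow-up it extends to a triple $(\ms B,\lambda,P)$ over $V$.

{\bf Step 3} (the stabilizers). By Proposition \ref{generic}(2) and Lemma \ref{faithful}, some $P_U$-admissible blow-up $\widetilde P\to P$ carries a vector bundle as in (3). In particular $\widetilde P$ has affine stabilizers. The map $\widetilde P\to P$ is projective and surjective, so $A_p=0$ for all points $p$ of $P$, by \eqref{sameA}. Also $\dim A_x\geq g$ on $V$ by semicontinuity. Thus $P$ is an isogeny torsor.

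By Proposition \ref{gauss}, there is a $U$-admissible blow-up $V'\to V$ such that an open substack of $P_{V'}$ meeting every fiber maps to $\widetilde P$ over $P$. By Lemma \ref{homog}(1) this open substack is all of $P_{V'}$. The map $P_{V'}\to\widetilde P$ is representable, so the bundle pulls back to one satisfying (3).
\end{proof}

\begin{corollary}\label{special}
Let $X$ be an $S$-stack, $R$ a valuation ring, and $x\in X(R)$ a point with generic value $x_\eta$ and special value $x_0$. Then $A_{x_\eta}$ extends to an abelian scheme over $R$ whose special fiber is geometrically isogenous to $A_{x_0}$.
\end{corollary}

\begin{proof}
Replace $X$ by the reduced closure of the image of $x_\eta$. Choose $U\subseteq X$ as in Proposition \ref{generic} and apply Proposition \ref{extend} with $V=X$. The point $x$ lifts to the blow-up. The pullback of $\ms B$ has the required properties, by Lemma \ref{homog}(1) and \eqref{sameA}.
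\end{proof}

\subsection{Completing along a closed substack}\label{pinch}

We use the existence of Ferrand pushouts \cite[Thm.~1.8,~\S4]{ahhr}. Given a closed immersion $Z\to X$ and an affine map $Z\to Z'$, the pushout exists among quasi-separated algebraic stacks. The maps from $X$ and $Z'$ to it are affine, and its structure sheaf is $\OO_X\times_{\OO_Z}\OO_{Z'}$. For affine schemes it is the spectrum of the fiber product of rings.

\begin{proposition}\label{tube}
Let $X$ be an $S$-stack and $Z\subseteq X$ a closed substack that has a completion. Then $X$ is a dense open substack of an $S$-stack in which the closure of $Z$ is complete. In particular, if $X_{\rm red}$ has a completion then so does $X$.
\end{proposition}

\begin{proof}
{\bf Step 1} (the pushout). Choose a completion $\ol Z$. By (B3) we may assume that $Z$ is the complement of a Cartier divisor in $\ol Z$. Let $X_\infty=X\amalg_Z\ol Z$. It is a stack over $S$, usually not of finite type, and it contains $\ol Z$ as a closed substack. The ideal $\ms I$ of $\ol Z$ is also the ideal of $Z$ in $X$.

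The affine map $j:X\to X_\infty$ is an open immersion. To see this, work smooth-locally, so that $X=\Spec C'$ and $X_\infty=\Spec C$, with $C'/I=(C/I)[1/t]$ for some $t\in C$. The map $C\to C'$ becomes an isomorphism after inverting $t$ or any element of $I$, and these elements generate the unit ideal of $C'$.

{\bf Step 2} (separatedness). Let $R$ be a valuation ring and $a:\Spec R\to X_\infty$ a map with generic point in $X$. Then $a^{-1}(X)=\Spec R_{\mathfrak p}$ for some prime $\mathfrak p$. We claim that $a(\mathfrak p)\in Z$ if $\mathfrak p$ is not maximal. Since $\ms I$ is a $j_*\OO_X$-module, $a^*\ms I$ is an $R_{\mathfrak p}$-module. Its image $J\subseteq R$ thus satisfies $rJ=J$ for all $r\notin\mathfrak p$. If $J$ contained such an $r$, we would get $J=R$ and then $R=R_{\mathfrak p}$. Hence $J\subseteq\mathfrak p$, as claimed.

Now let $a,b:\Spec R\to X_\infty$ be two $S$-maps, with an isomorphism over $S$ at the generic point. We show that it extends uniquely over $R$. If the generic point lands in $\ol Z$, this follows from the separatedness of $\ol Z$. Otherwise we may assume that $a^{-1}(X)=\Spec R_{\mathfrak p}\subseteq b^{-1}(X)$. The isomorphism extends uniquely over $R_{\mathfrak p}$ since $X$ is separated. If $\mathfrak p$ is not maximal, then $a(\mathfrak p)$ and hence $b(\mathfrak p)$ lie in $Z$. Both maps then send $\Spec R/\mathfrak p$ into $\ol Z$, so the isomorphism at $\mathfrak p$ extends uniquely over $R/\mathfrak p$. The two extensions glue uniquely, because $\Spec R$ is the Ferrand pushout of $\Spec R_{\mathfrak p}$ and $\Spec R/\mathfrak p$ along $\Spec\kappa(\mathfrak p)$. By the valuative criterion, the diagonal of $X_\infty\to S$ is proper.

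{\bf Step 3} (approximation). By \cite[Cor.~C]{rydh-abs}, we have $X_\infty=\varprojlim X_\alpha$ with affine transition maps and $X_\alpha$ finitely presented over $S$. For large $\alpha$ the stack $X_\alpha$ is separated over $S$, by Lemma \ref{seplimit} (whose proof does not use this section). Also $X$ is the preimage of an open $O_\alpha\subseteq X_\alpha$. Since $X$ and $\ol Z$ are of finite type, the affine maps $X\to O_\alpha$ and $\ol Z\to X_\alpha$ are closed immersions for large $\alpha$. The schematic closure of $X$ in $X_\alpha$ is the required stack. For the last assertion take $Z=X_{\rm red}$.
\end{proof}

\subsection{Removing a complete substack}\label{remove}

\begin{proposition}\label{glue}
Let $X$ be an $S$-stack and $D\subseteq X$ a complete closed substack. If $V=X-D$ is integral and has a completion, then $X$ has a completion.
\end{proposition}

\begin{proof}
Choose an integral completion $\ol V$. Its normalization in $V$ is finite over it, so we may assume that $\OO_{\ol V}$ is integrally closed in the direct image of $\OO_V$. Let $\Gamma\subseteq X\times_S\ol V$ be the schematic image of $V$, with projections $a:\Gamma\to X$ and $b:\Gamma\to\ol V$. The maps from $V$ to $V\times_S\ol V$ and to $X\times_SV$ are proper. Hence $a^{-1}(V)$ and $b^{-1}(V)$ both equal the image of $V$. Its complement is $\Gamma_D=a^{-1}(D)$.

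{\bf Step 1}. We show that $\Gamma_D\to\ol V$ is proper. Up to a field extension, each point $(x,v)$ of $\Gamma$ is the special value of a map from a discrete valuation ring whose generic value comes from $V$. By Corollary \ref{special}, both $A_x$ and $A_v$ are geometrically isogenous to the reduction of one abelian variety, and hence to each other.

Now suppose that $(x,v)\in\Gamma_D(F)$ and that $v$ extends to a point of $\ol V$ over a valuation ring $R$ of $F$. Then $A_v$ has good reduction by Corollary \ref{special}, so $A_x$ has potentially good reduction. Since $D$ is complete, $x$ extends after enlarging $R$. The resulting point of $D\times_S\ol V$ lies in the closed substack $\Gamma_D$. This proves properness. In particular $C=b(\Gamma_D)$ is a closed subset of $\ol V-V$.

{\bf Step 2}. Let $T$ be the henselization of a smooth chart of $\ol V$ at a point over $C$. We show that $\Gamma_T\to T$ is proper and surjective. Integral closure commutes with smooth and ind-\'etale base change, so every idempotent on $V_T$ extends to the local scheme $T$. Thus $V_T$ is connected. Its image in $\Gamma_T$ is dense by flatness, so $\Gamma_T$ is connected. The closed fiber of $\Gamma_T$ is non-empty, and it is proper by Step 1.

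By Olsson's theorem \cite[Thm.~1.1]{olsson}, a separated stack of finite type over a noetherian scheme admits a proper surjection from a quasi-projective scheme. Let $Q\to\Gamma_T$ be such a surjection. The closed fiber of $Q$ is proper, so it is open and closed in the closed fiber of a projective closure of $Q$. Lifting this decomposition over the henselian scheme $T$ gives $Q=Q'\amalg Q''$, where $Q'$ is proper over $T$ and $Q''$ has empty closed fiber.

The images of $Q'$ and $Q''$ in $\Gamma_T$ are closed. Their intersection has closed image in $T$ missing the closed point, so it is empty. By connectedness $Q''=\emptyset$. Hence $\Gamma_T\to T$ is proper. It is surjective since its image contains $V_T$.

{\bf Step 3}. Let $\ol X$ be obtained by gluing $X$ and $V'=\ol V-C$ along $V$. We have $b^{-1}(V')=b^{-1}(V)$. So $V\to X\times_SV'$ is the composite of the proper map $V\to b^{-1}(V)$ and a closed immersion. It follows that $\ol X$ is separated over $S$.

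Consider a good test $(R,x)$ for $\ol X$. If $x$ lies in $D$, it has a center in $D$. Otherwise $x$ lies in $V'$ and has a center in $\ol V$, and we are done unless the closed point lands in $C$. In that case, after enlarging $R$, the map $\Spec R\to\ol V$ factors through some $T$ as in Step 2. Surjectivity of $\Gamma_T\to T$ shows that $x$ lies in $V\cup C$, hence in $V$. So $x$ lifts to $\Gamma_T$, where it has a center by properness. Applying $a$ gives a center in $X$.
\end{proof}

\subsection{Branchvarieties}\label{branch}

A \emph{family of branchvarieties} of $\PP^n$ over $T$ is a flat proper map $Q\to T$ with geometrically reduced fibers, together with a finite $T$-map $Q\to\PP^n_T$. The \emph{numerical type} of a fiber consists of its Hilbert polynomial and, for each $i$, the total degree of its $i$-dimensional components. It is locally constant in families.

\begin{theorem}[Alexeev--Knutson {\cite[Thm.~0.4]{ak}}]\label{AK}
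Families of branchvarieties of $\PP^n$ of a fixed numerical type form a proper algebraic stack over $\Z$ with finite diagonal.
\end{theorem}

\begin{lemma}\label{bpf}
Let $P\to Y$ have finite diagonal and finite geometric fibers, and let $\ms E$ be a vector bundle on $P$. For some $e\geq1$, the sheaf $\OO(e)$ on $\PP(\ms E)$ is a quotient of the pullback of a coherent sheaf on $Y$.
\end{lemma}

\begin{proof}
Write $q:\PP(\ms E)\to Y$. It suffices to show that $q^*q_*\OO(e)\to\OO(e)$ is surjective for all sufficiently divisible $e$. The relative coarse space of $P$ is quasi-affine over $Y$, so we may assume that it equals $Y$. Working smooth-locally, we may assume that $Y$ is affine and that there is a finite flat cover $P'\to P$ of constant degree with $P'$ affine.

A point of $\PP(\ms E)$ has finitely many preimages in the projective $P'$-scheme $\PP(\ms E)_{P'}$. Some section of a positive power of $\OO(1)$ vanishes at none of them. Its norm is a section of a positive power of $\OO(1)$ on $\PP(\ms E)$ that does not vanish at the given point. We conclude by quasi-compactness.
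\end{proof}

\begin{proposition}\label{core}
Let $U$ be as in Proposition $\ref{generic}$, and let $V$ be any $S$-stack containing $U$ as an open substack. Some $U$-admissible blow-up of $V$ is integral and has a completion.
\end{proposition}

\begin{proof}
{\bf Step 1} (preparation). We may assume that $V$ is integral and carries $(\ms B,\lambda,P,\ms E)$ as in Proposition \ref{extend}. Lemma \ref{homog} gives a map $V\to P_{\cs}$. The open substack $(P_N)_{\cs}$ of $P_{\cs}$ has preimage $U$ and is quasi-projective over $S$. By Corollary \ref{chow}, some $(P_N)_{\cs}$-admissible blow-up of $P_{\cs}$ is open in a stack $Y$ that is projective over $S$. Replace $V$ by its strict transform and pull back the data. We now have a map $V\to Y$ such that $P\to Y$ has finite diagonal and finite geometric fibers.

Put $Q=\PP(\ms E)$. The map $Q\to V$ is representable, smooth and proper. For a geometric point $x$, the group $G_x$ acts faithfully on $Q_x$. Indeed, a subgroup acting trivially fixes any $p\in P_x$, so it lies in $G_p$, and it acts trivially on $\PP(\ms E_p)$.

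Lemma \ref{bpf} gives a coherent sheaf $\ms F$ on $Y$ and a $P$-map
\begin{equation}\label{finitemap}
Q\longrightarrow\PP(\ms F)\times_YP
\end{equation}
under which $\OO(1)$ pulls back to $\OO(e)$. This map is therefore finite.

{\bf Step 2} (the target). Write $\ms T=\ms T_{g,d}$ and $\ms M=\ms M_{g,d}$, and let $\ms P\to\ms T$ be the universal torsor. Consider
\[
\Pi=\PP(\ms F)\times\ms P\longrightarrow Y\times\ms T .
\]
Smooth-locally on the base, $\ms P$ can be identified with the universal abelian scheme. It then carries the very ample line bundle $\ms L$ that is the cube of the pullback of the Poincar\'e bundle along $(1,\lambda)$. Thus $\OO(1)\boxtimes\ms L$ locally embeds $\Pi$ in a projective space. Changing the identification replaces $\ms L$ by a translate, which is algebraically equivalent to it on fibers. So the numerical type of a reduced scheme finite over a geometric fiber of $\Pi$ is well defined.

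Let $\ms R\to Y\times\ms T$ classify flat proper families of algebraic spaces with geometrically reduced fibers and a finite map to the pullback of $\Pi$, having the numerical type of \eqref{finitemap}. For a flat proper family, factoring through a closed subscheme of projective space is a closed condition on the base. Hence $\ms R$ is smooth-locally a closed substack of a base change of the stack in Theorem \ref{AK}. By descent, $\ms R$ is algebraic and is proper with finite diagonal over $Y\times\ms T$. In particular it is proper over $S\times\ms M$, and so it is an $S$-stack.

{\bf Step 3} (the embedding). The family \eqref{finitemap} defines a separated map $V\to\ms R$. It is representable because $G_x$ acts faithfully on $Q_x$.

To see that it is quasi-finite, take fibers over a geometric point $y$ of $Y$. The stack $V_y$ has finitely many points, since $P_y$ does, and its stabilizers $K_x$ have dimension $g$. The stabilizers of $\ms R_y$ are finite over those of $\ms T$, so they have dimension at most $g$. The points of a geometric fiber of $V_y\to\ms R_y$ form a finite union of coset spaces of the latter groups by the former, so they are finite in number. By Zariski's Main Theorem, $V$ is a dense open substack of a stack $\ol V$ that is finite over $\ms R$.

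{\bf Step 4} (completeness). Let $v$ be a geometric point of $\ol V$, and let $\ms B_v$ be the abelian variety given by its image in $\ms M$. The identity component of the stabilizer of its image in $\ms T$ is $\ms B_v$. Since $\ol V\to S\times\ms T$ has finite diagonal, $A_v\to\ms B_v$ has finite kernel. By semicontinuity $\dim A_v\geq g$, so this map is an isogeny. A good test for $\ol V$ therefore has a center in $S\times\ms M$. As $\ol V$ is proper over $S\times\ms M$, the test has a center in $\ol V$.
\end{proof}

\subsection{Conclusion of the proof in the finite type case}\label{conclusion}

We prove that every $S$-stack $X$ has a completion. By noetherian induction we may assume this for all closed substacks other than $X$. By Proposition \ref{tube} we may then assume that $X$ is reduced and non-empty.

Choose $U\subseteq X$ as in Proposition \ref{generic}. Apply Proposition \ref{tube} to $X-U$ with its reduced structure. We obtain an $S$-stack $X_1$ containing $X$ as an open substack, and a complete closed substack $D\subseteq X_1$ with $X\cap(X_1-D)=U$. By Proposition \ref{core}, some $U$-admissible blow-up of $X_1-D$ is integral and has a completion. By (B1) it extends to an $X$-admissible blow-up $X_2\to X_1$. The preimage of $D$ in $X_2$ is complete, being projective over $D$. Proposition \ref{glue} gives a completion of $X_2$, and this is also a completion of $X$. \qed

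\section{Approximation results}\label{approx}

\subsection{Separatedness in inverse limits}

In the next lemma the diagonals are not assumed in advance to be separated.

\begin{lemma}\label{seplimit}
Let $\{X_\alpha\to S_\alpha\}$ be an inverse system of maps between stacks of finite presentation over $\Z$, with affine transition maps. If the limit $X_\infty\to S_\infty$ is separated, then so is $X_\alpha\to S_\alpha$ for large $\alpha$.
\end{lemma}

\begin{proof}
For $\alpha\leq\beta\leq\infty$ put $Q_\beta=X_\beta\times_{S_\beta}X_\beta$ and $\Delta_{\alpha\beta}=X_\alpha\times_{Q_\alpha}Q_\beta$. The map $X_\beta\to\Delta_{\alpha\beta}$ is the diagonal of the affine map $X_\beta\to X_\alpha\times_{S_\alpha}S_\beta$, so it is a closed immersion. Thus the proper map $X_\infty\to Q_\infty$ is the limit of the representable maps of finite type $\Delta_{\alpha\infty}\to Q_\infty$, and the transition maps are closed immersions. In such a system some member is proper \cite[Thm.~C]{rydh-approx}. For that $\alpha$, the map $\Delta_{\alpha\beta}\to Q_\beta$ is proper for large $\beta$ \cite[Prop.~B.3]{rydh-approx}. So is its restriction to $X_\beta$.
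\end{proof}

\begin{lemma}\label{model}
Let $f:X\to S$ be as in Theorem $\ref{main}$. There exist an affine map $S\to S_0$ to a stack of finite type over $\Z$ with affine stabilizers, a separated map of finite type $X_0\to S_0$, and a closed immersion $X\to X_0\times_{S_0}S$ over $S$. The last map can be taken to be an isomorphism if $f$ is finitely presented.
\end{lemma}

\begin{proof}
By \cite[Thm.~A,~Cor.~C]{rydh-abs}, we can write $S=\varprojlim S_\alpha$ with affine transition maps and $S_\alpha$ finitely presented over $\Z$, and $X$ is closed in a stack $X'$ of finite presentation over $S$. For large $\alpha$, the stack $S_\alpha$ has separated diagonal \cite[Thm.~C]{rydh-approx} and affine stabilizers \cite[Thm.~2.8]{hr}, and $X'$ descends to a cartesian system $X'_\alpha\to S_\alpha$. If $f$ is finitely presented, take $X'=X$ and $X_\alpha=X'_\alpha$. Otherwise let $X_\alpha$ be the schematic image of $X$ in $X'_\alpha$. In both cases $X=\varprojlim X_\alpha$, and Lemma \ref{seplimit} applies.
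\end{proof}

\subsection{Proofs of the main theorems}

Fix $X_0\to S_0$ as in Lemma \ref{model}. A point of $X$ and its image in $X_0$ have the same group $K_x$.

\begin{proof}[Proof of Theorem $\ref{main}$]
By \S\ref{conclusion} there is a completion $\ol X_0$ of $X_0$ over $S_0$. Its base change to $S$ is complete and finitely presented. If $f$ is finitely presented, this is the required completion. In general it contains $X$ as a quasi-compact locally closed substack, and we take the schematic closure of $X$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{criterion}$]
Part (1) is Corollary \ref{special} for $X_0$. Applied to a compactification, it gives the necessity in (2).

Conversely, suppose that every test for $f$ is good. By Theorem \ref{main} and passage to the closure, there is a completion $\ol X$ in which $X$ is dense. We show that any such $\ol X$ is universally closed over $S$. We may assume that $S$ is affine. Lemma \ref{model} for $\ol X$ (in whose proof $S_0$ can now be taken affine) and Olsson's theorem give a proper surjection $Q\to\ol X$ from a subscheme $Q\subseteq\PP^n_S$. Let $Q'$ be the closure of $Q_X$ in $\PP^n_S$. Every point of $Q'$ is the center of a test whose generic value lies in $Q_X$. That test has a center in $\ol X$, hence in $Q$. Since $\PP^n_S$ is separated, we get $Q'\subseteq Q$. The image of $Q'$ in $\ol X$ is closed and contains $X$. So the proper $S$-scheme $Q'$ surjects onto $\ol X$, which proves (2).

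For (3), let $X$ be complete and open in $X'$. A point of the closure of $X$ is the center in $X'$ of a test with generic value in $X$. The test is good by (1), so it has a center in $X$. The two centers agree because $X'$ is separated. Thus $X$ is closed in $X'$. Conversely, if $X$ is closed in a completion, then it is complete.
\end{proof}

\appendix

\section{Some facts about blow-ups of algebraic stacks}

Stacks are again of finite type over $\Z$, and their stabilizers are arbitrary unless we say otherwise. These results are auxiliary. Flattening for stacks has been announced by Rydh, who treats proper maps in \cite{rydh-flat}. The passage through $\pi_0$ in Proposition \ref{gauss} is his method of smooth d\'evissage \cite{rydh-sheaves,rydh-abs}. We give proofs because we need control of the centers.

We use the following fact \cite[I,~5.4.3]{rg}. It holds on stacks because Fitting ideals commute with base change.
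\begin{enumerate}
\item[(F)] Let $\ms F$ be coherent on $Y$ and locally free of rank $r$ on $U$. Blow up the product of $\mathrm{Fitt}_r(\ms F)$ and an ideal defining $Y-U$. Then the pullback of $\ms F$, modulo its sections vanishing on $U$, is locally free of rank $r$.
\end{enumerate}

\subsection{Blow-ups of a smooth cover}

\begin{proposition}\label{gauss}
Let $T\to Y$ be smooth, $U\subseteq Y$ open, and $\widetilde T\to T$ a $T_U$-admissible blow-up. There exist a $U$-admissible blow-up $Y'\to Y$ and an open $T^\circ\subseteq T_{Y'}$, containing $T_U$ and dense in every geometric fiber over $Y'$, such that $T^\circ\to T$ factors through $\widetilde T$.
\end{proposition}

\begin{proof}
By induction we may assume that $\widetilde T$ is the blow-up of one ideal $\ms I$. We must make $\ms I$ invertible on a fiberwise dense open substack, and for this we may assume that $T$ is a scheme. Factor $T\to Y$ through $Y_1=\pi_0(T/Y)$ \cite[6.8]{lmb}. Then $Y_1\to Y$ is representable and \'etale, possibly non-separated, and $T\to Y_1$ is smooth with geometrically integral fibers. For such a map there is a smallest ideal $\ms C\subseteq\OO_{Y_1}$ with $\ms I\subseteq\ms C\OO_T$, and it commutes with every base change \cite[Thm.~6.3]{rydh-sheaves}. We call it the content of $\ms I$.

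Suppose that $\ms C$ is invertible. Then $\ms I=\ms C\ms J$ for an ideal $\ms J$, whose content is the unit ideal by the minimality of $\ms C$. So $\ms J$ is non-zero on every fiber over $Y_1$, and it is the unit ideal at the generic point of each fiber. It therefore suffices to make $\ms C$ invertible by blowing up $Y$.

Choose opens $U=V_0\subseteq\dots\subseteq V_r=Y$ such that $Y_1\to Y$ is finite of constant degree over each reduced stratum $V_i-V_{i-1}$. This condition survives base change. By induction and (B1), we are reduced to the following case: $\ms C$ is invertible over $U$, and $Y_1$ is finite of degree $d$ over $Z=Y-U$.

By (F) there is an ideal $\ms C'$ on $Y_1$, with zero set the preimage of $Z$, whose blow-up makes $\ms C$ invertible. Smooth-locally near a point of $Z$, choose sections $s_1,\dots,s_d$ of $Y_1\to Y$ that split the cover over $Z$, and put
\[
\ms N=s_1^*\ms C'\cdots s_d^*\ms C' .
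\]
Two sections of an \'etale map that agree at a point agree near it, and $\ms N$ is the unit ideal away from $Z$. So $\ms N$ is independent of the choices. It descends to an ideal on $Y$ that is trivial on $U$.

After blowing up $\ms N$, each $s_i^*\ms C'$ is invertible. Since the $s_i$ are open immersions covering the preimage of $Z$, the ideal $\ms C'$ is invertible too. Then $\ms C$ is locally principal. It is invertible away from the Cartier divisor defined by $\ms C'$, so it is invertible everywhere.
\end{proof}

\subsection{Flattening and Chow's lemma}

\begin{corollary}\label{flatten}
Let $X\to Y$ be representable, and flat over an open $U\subseteq Y$. For some $U$-admissible blow-up $Y'\to Y$ as in {\rm(B3)}, the strict transform $X'$ is flat over $Y'$. If $X\to Y$ is separated and an isomorphism over $U$, then $X'\to Y'$ is an open immersion. Consequently, a section over $U$ of any proper representable map to $Y$ extends after a $U$-admissible blow-up.
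\end{corollary}

\begin{proof}
Let $T\to Y$ be a smooth cover by an affine scheme. By Raynaud--Gruson \cite[I,~5.7.9]{rg}, the strict transform of $X_T$ is flat over some $T_U$-admissible blow-up $\widetilde T$. Apply Proposition \ref{gauss} and (B3). The pullback of that strict transform to $T^\circ$ is a flat closed subspace of $X_{T^\circ}$ that is everything over $U$. It is therefore the schematic closure of the part over $U$, which is $X'_{T^\circ}$. Since $T^\circ\to Y'$ is smooth and surjective, $X'$ is flat.

In the second assertion, the diagonal of $X'\to Y'$ is a schematically dense closed immersion. So $X'\to Y'$ is a flat monomorphism, hence an open immersion. For the third assertion, apply the second to the closure of the section.
\end{proof}

\begin{corollary}\label{chow}
Let $h:X\to S$ be representable and separated, and let $j:U\to X$ be an open substack that is quasi-projective over $S$. Some $U$-admissible blow-up of $X$ is quasi-projective over $S$.
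\end{corollary}

\begin{proof}
Choose an immersion $U\to\PP(\ms F)$ over $S$, with schematic closure $Y$. Apply (F) to the image of $h^*\ms F\to j_*\OO_U(1)$. We may then assume that $U$ is schematically dense and that $U\to Y$ extends to $X\to Y$. By separatedness this map is an isomorphism over $U$. By Corollary \ref{flatten}, a strict transform of $X$ is open in a blow-up of $Y$.
\end{proof}

The next statement also appears in \cite{rydh-flat}. The proof below is Chevalley's argument for homogeneous spaces.

\begin{lemma}\label{genqp}
Let $S$ have affine stabilizers, and let $h:M\to S$ be representable and separated with $M$ integral. Some dense open substack of $M$ is quasi-projective over $S$.
\end{lemma}

\begin{proof}
Replace $S$ by a dense open substack of the schematic image of $M$. By \cite[Prop.~2.6]{hr} we may then assume that $S$ has affine diagonal. Let $p:W\to M$ be a smooth cover by an affine scheme. The maps $p$ and $q=hp$ are affine, and the graph $W\to W\times_SM$ is a closed immersion. Its ideal is the kernel of $h^*q_*\OO_W\to p_*\OO_W$. For a large coherent $\ms F\subseteq q_*\OO_W$, this ideal is generated by $\ms K=\ker(h^*\ms F\to p_*\OO_W)$.

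On a dense open $U\subseteq M$ the sheaf $h^*\ms F/\ms K$ is locally free, so it defines a map from $U$ to a Grassmannian of $\ms F$. For an $S$-map $x:T\to U$, the corresponding point of the Grassmannian determines the closed subspace $W\times_MT\subseteq W\times_ST$. This subspace is a smooth cover of $T$ on which $x$ agrees with $p$, so it determines $x$. The map to the Grassmannian is thus a monomorphism, and so it is quasi-affine.
\end{proof}

\subsection{Extending maps to separated stacks}

The following descent result is proved by adapting Weil's argument for rational maps to group schemes.

\begin{proposition}\label{weil}
Let $\ms T$ be a stack that is separated over $\Z$, let $U\subseteq V$ be open, and let $\sigma:U\to\ms T$ be a map. Let $W\to V$ be a smooth cover by a scheme. If $W_U\to\ms T$ extends over a $W_U$-admissible blow-up of $W$, then $\sigma$ extends over a $U$-admissible blow-up of $V$.
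\end{proposition}

\begin{proof}
By Proposition \ref{gauss}, after blowing up $V$ and shrinking the cover we have an extension $\tau:W\to\ms T$. Put $W_2=W\times_VW$. The algebraic space $\Isom(\mathrm{pr}_1^*\tau,\mathrm{pr}_2^*\tau)$ is proper over $W_2$. The descent datum of $\sigma$ is a section $c$ of it over $(W_2)_U$. By Corollary \ref{flatten}, $c$ extends over an admissible blow-up of $W_2$. Apply Proposition \ref{gauss} to $W_2\to V$, and then (B3). We may now assume that $U$ is schematically dense, and that the largest open $\Omega\subseteq W_2$ over which $c$ extends is dense in each geometric fiber $W_x\times W_x$.

Extensions of $c$ are unique, and remain so after smooth base change. Hence their existence can be checked on a smooth cover. The identities
\[
c(w_2,w_1)=c(w_1,w_2)^{-1},\qquad c(w_1,w_3)=c(w_2,w_3)\circ c(w_1,w_2)
\]
then show that $\Omega$ is symmetric and transitive. Put $W^\circ=\mathrm{pr}_1(\Omega)$. This open subscheme contains $W_U$ and surjects onto $V$. On each geometric fiber $W^\circ_x$, the relation $\Omega_x$ is an equivalence relation with open classes. The product of any two classes meets the dense set $\Omega_x$, so there is only one class. Therefore $\Omega=W^\circ\times_VW^\circ$. The cocycle condition holds by density, so $\tau|_{W^\circ}$ descends to an extension of $\sigma$.
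\end{proof}

\subsection{Faithful vector bundles}

The idea of embedding an atlas in some $\PP(\ms F)$ and then flattening $\ms F$ is used in \cite[Thm.~3.1]{fingen}, for stacks with quasi-affine diagonal; see also \cite{rydh-flat}. We need a version with a prescribed open substack and no hypothesis on the stabilizers outside it.

\begin{lemma}\label{faithful}
Let $j:U\to X$ be a connected open substack with affine diagonal and the resolution property. Some $U$-admissible blow-up of $X$ carries a vector bundle $\ms E$ such that the stabilizer of each geometric point $x$ acts faithfully on $\PP(\ms E_x)$.
\end{lemma}

\begin{proof}
By (B3) we may assume that $j$ is affine. Let $W\to X$ be a smooth cover by an affine scheme. This map is separated, and $W_U\to X$ is affine. By Corollary \ref{chow}, some $W_U$-admissible blow-up $\widetilde W$ of $W$ admits an immersion into $\PP(\ms F)$ with $\ms F$ coherent on $X$.

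We may assume that $\ms F|_U$ is locally free. Indeed, choose a surjection $\ms G\to\ms F|_U$ from a vector bundle. Since $j_*$ is exact, $\ms F\times_{j_*j^*\ms F}j_*\ms G$ surjects onto $\ms F$. A large coherent subsheaf of it still surjects onto $\ms F$ and restricts to $\ms G$, and we replace $\ms F$ by this subsheaf.

By Proposition \ref{gauss} and (F), there is a $U$-admissible blow-up $X'$ as in (B3) with two properties. First, an open $W^\circ\subseteq W_{X'}$ surjecting onto $X'$ maps to $\widetilde W$ over $W$. Second, $\ms F_{X'}$ has a locally free quotient $\ms E$ that agrees with it over $U$. The map $W^\circ\to\widetilde W_{X'}$ is a monomorphism, because its composite to $W_{X'}$ is one. Hence $W^\circ\to\PP(\ms F_{X'})$ is a monomorphism. It factors through $\PP(\ms E)$ since $W_U$ is schematically dense in $W^\circ$.

As $W^\circ$ is a scheme, the stabilizer of a geometric point $x$ of $X'$ acts freely on the non-empty fiber $W^\circ_x$. It therefore acts faithfully on $\PP(\ms E_x)$.
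\end{proof}

\end{document}
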